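# Treewidth Faster than $2^n$ in Polynomial Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynamic programming over subsets computes the treewidth of an $n$-vertex graph in time $O^*(2^n)$. This method and its faster successors need exponential space, while the best published polynomial-space algorithm takes time $O(2.6151^n)$. We give a randomised polynomial-space algorithm with running time $O(1.849^n)$. We also give a quantum algorithm with $O(1.36^n)$ gates and polynomially many qubits, which is faster than the published quantum algorithms even when those may use exponential memory. Both results follow from a reduction of treewidth to *undirected* connectivity in an implicitly given graph.

## 1 Introduction

Tree decompositions of small width are used throughout computer science. They make monadic second-order properties of graphs decidable in linear time [8], and they govern the cost of inference in graphical models [15] and of simulating quantum circuits by tensor contraction [16].

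The basic problem is to compute the *treewidth* $\operatorname{tw}(G)$ of a given graph, together with a decomposition of this width. It is NP-hard [2]. The standard exact algorithm builds an elimination ordering one vertex at a time and stores every vertex set that it reaches. It takes $O^*(2^n)$ time and space [6], where $O^*$ hides polynomial factors. Using the potential maximal cliques of Bouchitté and Todinca [7], the running time was lowered to $O(1.8899^n)$ by Fomin, Kratsch, Todinca, and Villanger [10], and to $O(1.7347^n)$ by Fomin and Villanger [12].

All these algorithms store exponentially large tables. Whether such tables can be avoided without losing time is a recurring question for exact algorithms [19]. For treewidth, Bodlaender, Fomin, Koster, Kratsch, and Thilikos gave polynomial-space algorithms running in time $O^*(4^n)$ and $O(2.9512^n)$ [6]. Fomin and Villanger improved this to $O(2.6151^n)$ [11]. Kļevickis, Prūsis, and Vihrovs then obtained quantum speed-ups [14], the fastest of which again needs exponential memory. To our knowledge, it remained open whether polynomial space suffices to match even the $2^n$ bound of the basic dynamic program.

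**Table 1.** Running times for computing treewidth.

| Model | Published, exponential space | Published, polynomial space | This paper, polynomial space |
|---|---|---|---|
| Classical | $O(1.7347^n)$ [12] | $O(2.6151^n)$ [11] | $O(1.849^n)$, randomised |
| Quantum | $O(1.538^n)$ [14] | $O(1.618^n)$ [14] | $O(1.36^n)$ |

We show that polynomial space suffices to go strictly below $2^n$.

**Theorem 1.1.** *The treewidth of an $n$-vertex graph and an optimal tree decomposition can be computed with probability at least $2/3$*

- *by a randomised algorithm in time $O(1.849^n)$ and polynomial space, and*
- *by a uniform quantum circuit with $O(1.36^n)$ gates on polynomially many qubits, without quantum random access memory.*

The classical algorithm needs randomness, and it is slower than the exponential-space algorithm of [12]. We do not improve the deterministic polynomial-space bound.

The dynamic program is a reachability problem in a *directed* graph on vertex sets. The earlier polynomial-space algorithms handle it by divide and conquer. Our starting point is that the directions can be ignored. If the treewidth is too large, then a bramble provides an invariant that every step preserves both forwards and backwards. This is a form of the monotonicity of graph searching, due to Seymour and Thomas [18] and, for the game corresponding to elimination orderings, to Dendris, Kirousis, and Thilikos [9]. In an undirected graph, a random walk finds a nearby target in time nearly linear in the size of the graph [1]. A quantum walk needs only the square root of this time [3, 4]. This already gives the bounds $O^*(2^n)$ and $O^*(2^{n/2})$.

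To get below $2^n$ we shrink the graph on which we walk. We take a central bag of an optimal decomposition and distinguish two cases.

- If removing the bag leaves only small components, then the bag has a short description. We guess it and check the components one at a time. Guessing a central bag is also the approach of [6, 11], and we use a counting lemma from [11].
- If there is a large component, then the walk first builds up the side opposite to it. It then *switches sides* and takes the large component apart again. Only one of the two sides has to be remembered at a time.

Section 2 collects the definitions and the known results that we use. Section 3 gives the reduction to undirected connectivity, and Section 4 gives the two search algorithms. Appendix A proves two standard facts.

## 2 Preliminaries

**Graphs.** Let $G=(V,E)$ have $n\ge1$ vertices. We assume that $G$ is connected, since components can be treated separately. For $S\subseteq V$, let $N(S)$ be the set of vertices outside $S$ with a neighbour in $S$, and let $N[S]=S\cup N(S)$. The *components* of $S$ are the vertex sets of the components of $G[S]$. Logarithms are binary. We write $\varphi=(1+\sqrt5)/2$ and $\ell=\lfloor\log n\rfloor+1$.

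We call a set *compact* if it has at most $\ell$ components. The *load* of a set $P$ is
$$\|P\|:=|P|+|N[P]|=2|P|+|N(P)|.$$
Both $|N[P]|$ and $\|P\|$ are monotone under inclusion. The next lemma is a form of the Fomin–Villanger bound on connected sets [11].

**Lemma 2.1 (Counting).** *At most $(n+1)^\ell 2^m$ compact sets satisfy $|N[P]|\le m$. At most $(n+1)^\ell\varphi^m$ compact sets satisfy $\|P\|\le m$.*

*Proof.* Fix $p,q>0$ with $p+q=1$ and a set $Z$ of at most $\ell$ vertices. Start by accepting the vertices of $Z$. While some undecided vertex has an accepted neighbour, take the first such vertex. Accept it with probability $p$ and reject it otherwise.

If $Z$ consists of one vertex from each component of $P$, then the process ends with accepted set $P$ with probability $p^{|P|-|Z|}q^{|N(P)|}$. There are at most $(n+1)^\ell$ choices of $Z$, so
$$\sum_{P\text{ compact}}p^{|P|}q^{|N(P)|}\le(n+1)^\ell.$$
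Take $p=q=1/2$ for the first bound, and $p=\varphi^{-2}$, $q=\varphi^{-1}$ for the second. ∎

**Treewidth and Elimination.** A *tree decomposition* is a tree with a bag $X_t\subseteq V$ at each node $t$. Every edge of $G$ lies in some bag, and the nodes whose bags contain a given vertex form a non-empty subtree. Its *width* is the largest bag size minus one. The treewidth is the minimum possible width.

Fix an integer $k\ge0$. For $v\notin S$, let $C(S,v)$ be the component of $S\cup\{v\}$ that contains $v$. We say that $v$ is *eliminable after $S$* if
$$|N(C(S,v))|\le k.$$
An ordering of a vertex set is *valid* if each vertex is eliminable after its predecessors. A set is *feasible* if it has a valid ordering. Neighbourhoods are always taken in $G$.

Vertices in other components of $S\cup\{v\}$ do not affect $C(S,v)$. Hence a set is feasible if and only if all its components are feasible. We prove the following two standard facts in Appendix A.

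**Lemma 2.2.** *If $K$ is contained in a bag of a tree decomposition of width at most $k$, then $V\setminus K$ is feasible.*

**Lemma 2.3.** *An optimal tree decomposition can be computed in polynomial time with $O(n^2)$ tests of the form "is $\operatorname{tw}(G')\le k$?" on connected graphs with at most $n$ vertices.*

**Brambles and Central Bags.** Two vertex sets *touch* if they intersect or are joined by an edge. A *bramble* is a family of non-empty connected sets that pairwise touch. Its *order* is the minimum size of a set meeting all its members.

**Theorem 2.4 (Seymour and Thomas [18]).** *If $\operatorname{tw}(G)>k$, then $G$ has a bramble of order at least $k+2$.*

A clique tree of an optimal minimal triangulation is an optimal tree decomposition whose bags are potential maximal cliques. The characterisation of these sets by Bouchitté and Todinca gives the following statement.

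**Theorem 2.5 ([7]).** *$G$ has a tree decomposition of minimum width in which every bag $\Omega$ is non-empty and has these properties:*

- **(P1)** *No component $C$ of $V\setminus\Omega$ has $N(C)=\Omega$.*
- **(P2)** *Any two distinct non-adjacent vertices of $\Omega$ both lie in $N(C)$ for some component $C$ of $V\setminus\Omega$.*

**Lemma 2.6 (Central Bag).** *Every tree decomposition has a bag $\Omega$ such that $\|C\|\le n$ for all components $C$ of $V\setminus\Omega$.*

*Proof.* An edge $tt'$ of the tree partitions $V$ into $A=X_t\cap X_{t'}$ and two sides with no edge between them. Orient $tt'$ towards the larger side, breaking ties arbitrarily. Let $\Omega$ be the bag of a sink. Each component $C$ of $V\setminus\Omega$ lies in the smaller side $L$ of some edge at the sink. Thus $\|C\|\le2|L|+|A|\le n$. ∎

**Search Graphs.** A *search graph* is a simple undirected graph of maximum degree $O(n)$ with a start node and a set of marked nodes. Its nodes are encoded by strings of polynomial length. We require a procedure that runs in time $n^{O(\log n)}$ and polynomial space and does the following: it decides whether a string is a node, decides whether the node is marked, and lists its neighbours.

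A search graph is *positive* if some marked node is within distance $4n$ of the start. It is *negative* if no marked node is reachable from the start.

**Lemma 2.7 (Search).** *Given a bound $M\le2^{O(n)}$ on the number of nodes, positive and negative search graphs can be distinguished with bounded error*

1. *by a randomised algorithm in time $M\cdot n^{O(\log n)}$ and polynomial space, and*
2. *by a quantum circuit with $\sqrt M\cdot n^{O(\log n)}$ gates on polynomially many qubits.*

We prove this lemma in Section 4.

## 3 Reducing Treewidth to Undirected Connectivity

**Theorem 3.1 (Reduction).** *For every $G$ and $k$ there is a search graph with at most $2^{0.8866n}n^{O(\log n)}$ nodes that is positive if $\operatorname{tw}(G)\le k$ and negative otherwise. Its procedure is uniform in $G$ and $k$.*

We postpone the construction and first derive the main result.

*Proof of Theorem 1.1.* We have $2^{0.8866}<1.849$ and $2^{0.4433}<1.36$. By Theorem 3.1 and Lemma 2.7, we can test whether $\operatorname{tw}(G)\le k$ within the stated bounds, with an exponential factor to spare. Repeat each test $O(n)$ times to make its error probability exponentially small, and apply Lemma 2.3. ∎

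### 3.1 Reversible Steps

Suppose that $\operatorname{tw}(G)>k$, and fix a bramble of order at least $k+2$. Call a vertex set *dirty* if it contains a member of the bramble, and *clean* otherwise. The bramble is used only in the analysis.

**Lemma 3.2 (Invariant).**

1. *If $v$ is eliminable after $S$, then $S$ is clean if and only if $S\cup\{v\}$ is clean.*
2. *If $|K|\le k+1$, then $V\setminus K$ is dirty. Moreover, for every component $C$ of $V\setminus K$, exactly one of $C$ and $V\setminus(K\cup C)$ is dirty.*

*Proof.* For the first claim, note that subsets of clean sets are clean. Conversely, suppose that $S$ is clean but $S\cup\{v\}$ contains a member $B$. Let $C=C(S,v)$. Then $v\in B$, and $B\subseteq C$ because $B$ is connected.

The set $N(C)\cup\{v\}$ has at most $k+1$ vertices, so some member $B'$ avoids it. Since $B'$ is connected, either $B'\subseteq C\setminus\{v\}$ or $B'\cap N[C]=\emptyset$. In the first case $S$ is dirty. In the second case $B$ and $B'$ do not touch. Both are contradictions.

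For the second claim, some member avoids $K$ and thus lies in one component of $V\setminus K$. Members contained in $C$ and in $V\setminus(K\cup C)$ would not touch. ∎

This lemma already gives a search graph with $2^n$ nodes. Take all subsets of $V$, and join $S$ to $S\cup\{v\}$ whenever $v$ is eliminable after $S$. Start at $\emptyset$ and mark $V$. If $\operatorname{tw}(G)\le k$, then Lemma 2.2 with $K=\emptyset$ gives a path of length $n$. Otherwise every reachable set is clean, while $V$ is dirty.

The smaller search graph works in the same way. Every node carries an *assertion* that a certain set is clean or dirty. When $\operatorname{tw}(G)>k$, the assertion at the start is true, adjacent nodes have equivalent assertions, and marked nodes have false assertions.

The graph has two parts. Put $\gamma=0.1135$. The first part handles a central bag whose components all have at most $\gamma n$ vertices. The second part handles the remaining case.

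Both parts check components one at a time. Let $F_1,\dots,F_m$ be the components of a set $Z$, ordered by their smallest vertices. A *stage* of $Z$ is the empty set or a set of the form
$$F_1\cup\dots\cup F_{j-1}\cup U'\qquad\text{with }1\le j\le m\text{ and }U'\subseteq F_j.$$
If $Z$ is feasible, then it has a valid ordering all of whose prefixes are stages: concatenate valid orderings of $F_1,\dots,F_m$.

### 3.2 Small Components

The first part has two types of nodes.

- **Guess nodes** $[P]$, where $P$ is compact and $\|P\|\le(1+\gamma)n+1$. They assert that $\emptyset$ is clean.
- **Check nodes** $[P,X,U]$, where $[P]$ is a guess node, $X\subseteq P$, and $|X|\le1$. For $K=N(P)\cup X$, we require that $|K|\le k+1$, that every component of $V\setminus K$ has at most $\gamma n$ vertices, and that $U$ is a stage of $V\setminus K$. They assert that $U$ is clean.

We add the following edges whenever both ends are nodes:

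1. $[P]$ is joined to $[P\cup\{v\}]$ for $v\notin P$.
2. $[P]$ is joined to $[P,X,\emptyset]$.
3. $[P,X,U]$ is joined to $[P,X,U\cup\{v\}]$ if $v$ is eliminable after $U$.

A check node is marked if $U=V\setminus K$. The start node of the whole graph is $[\emptyset]$.

**Lemma 3.3 (Describing the Bag).** *Let $\Omega\ne\emptyset$ satisfy (P2), and suppose that all components of $V\setminus\Omega$ have at most $c$ vertices, where $c\ge0$. Then there are a compact set $P$ with $\|P\|\le n+c+1$ and a set $X\subseteq P$ with $|X|\le1$ such that $\Omega=N(P)\cup X$.*

*Proof.* Let $t=n-|\Omega|$. For $x\in\Omega$, let $Z_x$ be the union of the components of $V\setminus\Omega$ that contain a neighbour of $x$.

**Case 1: $|Z_x|\le(t+c)/2$ for some $x$.** Put $P=Z_x\cup\{x\}$ and $X=\{x\}$. The set $P$ is connected, and (P2) gives $N(P)=\Omega\setminus\{x\}$. Therefore
$$\|P\|=2|Z_x|+|\Omega|+1\le n+c+1.$$

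**Case 2: $|Z_x|>(t+c)/2$ for all $x$.** Say that a component $F$ of $V\setminus\Omega$ *covers* the vertices in $N(F)$. If we draw $F$ with probability $|F|/t$, then each $x\in\Omega$ is covered with probability greater than $1/2$. So every non-empty subset of $\Omega$ has more than half of its vertices covered by a single component. Choosing such components repeatedly, we get a list of at most $\ell$ distinct components that together cover $\Omega$.

Let $P$ be the union of the longest prefix of this list whose total size is at most $(t+c)/2$. If the prefix is the whole list, then $N(P)=\Omega$. Otherwise $|P|>(t-c)/2$. The components outside $P$ then have total size less than $(t+c)/2$, so every $Z_x$ meets $P$. Again $N(P)=\Omega$.

Take $X=\emptyset$. The set $P$ is compact, and $\|P\|=2|P|+|\Omega|\le n+c$. ∎

**Lemma 3.4 (Completeness for Small Components).** *Let $\Omega$ be a non-empty bag with (P2) in a tree decomposition of width at most $k$. If all components of $V\setminus\Omega$ have at most $\gamma n$ vertices, then a marked node is within distance $2n+1$ of $[\emptyset]$.*

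*Proof.* Take $P$ and $X$ from Lemma 3.3 with $c=\gamma n$. List the components of $P$ one after another, each in breadth-first order. Every prefix of this list is compact and has load at most $\|P\|$. This gives a path from $[\emptyset]$ to $[P]$.

Next we move to $[P,X,\emptyset]$. By Lemma 2.2, the set $V\setminus\Omega$ is feasible. Following a valid ordering whose prefixes are stages, we reach the marked node $[P,X,V\setminus\Omega]$. ∎

**Lemma 3.5 (Size).** *The first part has at most $\varphi^{(1+\gamma)n}2^{\gamma n}n^{O(\log n)}$ nodes.*

*Proof.* Lemma 2.1 bounds the number of sets $P$. For each of them there are at most $n+1$ choices of $X$, and then at most $n2^{\gamma n}+1$ stages. ∎

### 3.3 A Large Component

The prefixes of a valid ordering of a connected set can have many components. To count them, we first show that a suitable ordering keeps them close to compact. The ordering processes the largest subtree first, in the spirit of Sethi and Ullman [17].

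**Lemma 3.6 (Ordering).** *Every connected feasible set $D$ has a valid ordering with the following property. For every prefix $S$ there is a set $Y\subseteq D$ with $|Y|\le\log|D|$ such that $S\cup Y$ has at most $\log|D|+1$ components.*

*Proof.* We use induction on $|D|$. Let $v$ be the last vertex of some valid ordering. Then $D\setminus\{v\}$ is feasible, and so are its components $D_1,\dots,D_m$. Sort them by non-increasing size. Concatenate the orderings that the induction hypothesis gives for them, and append $v$. This ordering is valid, because there are no edges between different $D_i$ and $v$ has the same predecessors as before.

For $S=\emptyset$ and $S=D$, take $Y=\emptyset$. For $S\subseteq D_1$, apply the induction hypothesis. Otherwise
$$S=D_1\cup\dots\cup D_{j-1}\cup S',$$
where $j\ge2$ and $S'$ is a prefix of the ordering of $D_j$. Let $Y'$ be the set given for $S'$, and put $Y=Y'\cup\{v\}$. The set $D_1\cup\dots\cup D_{j-1}\cup\{v\}$ is connected. Hence both the size of $Y$ and the bound on the number of components grow by at most one. Since $|D_j|\le|D|/2$, the claim follows. ∎

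Let $\mathcal F$ be the family of all sets obtained by deleting at most $\ell$ vertices from a compact set $P$ with
$$|N[P]|\le(1-\gamma)n\qquad\text{or}\qquad\|P\|\le n.$$
The second part has three types of nodes.

- **Forward nodes** $\langle S\rangle^+$ for $S\in\mathcal F$. They assert that $S$ is clean.
- **Backward nodes** $\langle S\rangle^-$ for $S\in\mathcal F$. They assert that $S$ is dirty.
- **Switch nodes** $\langle C,D,U\rangle$. Here $C$ and $D$ are distinct components of $V\setminus K$ for a set $K=N(C)=N(D)$ with $|K|\le k+1$. For $Z=V\setminus(K\cup C\cup D)$, we require that every component of $Z$ has at most $n/2$ vertices and that $U$ is a stage of $Z$. They assert that $D\cup U$ is clean.

We add the following edges whenever both ends are nodes:

4. $[\emptyset]$ is joined to $\langle\emptyset\rangle^+$.
5. If $v$ is eliminable after $S$, then $\langle S\rangle^+$ is joined to $\langle S\cup\{v\}\rangle^+$, and $\langle S\rangle^-$ is joined to $\langle S\cup\{v\}\rangle^-$.
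6. $\langle D\rangle^+$ is joined to $\langle C,D,\emptyset\rangle$.
7. $\langle C,D,U\rangle$ is joined to $\langle C,D,U\cup\{v\}\rangle$ if $v$ is eliminable after $U$.
8. $\langle C,D,Z\rangle$ is joined to $\langle C\rangle^-$, where $Z$ is as above.

The only marked node in this part is $\langle\emptyset\rangle^-$.

**Lemma 3.7 (Completeness for a Large Component).** *Let $\Omega$ be a bag with (P1) and (P2) in a tree decomposition of width at most $k$. Suppose that all components of $V\setminus\Omega$ have load at most $n$, and that one of them has more than $\gamma n$ vertices. Then a marked node is within distance $n+3$ of $[\emptyset]$.*

*Proof.* Let $C$ be such a large component and put $K=N(C)$. By (P1), there is a vertex $x\in\Omega\setminus K$. Let $D$ be the component of $V\setminus K$ that contains $x$. Then $D\ne C$.

By (P2), every other vertex $y\in\Omega$ is adjacent to $x$, or there is a component $F$ of $V\setminus\Omega$ with $x,y\in N(F)$. Such an $F$ lies in $D$. Hence $\Omega\setminus K\subseteq D$ and $N(D)=K$.

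All remaining components of $V\setminus K$ avoid $\Omega$, so they are components of $V\setminus\Omega$. They have load at most $n$ and thus at most $n/2$ vertices. Let $Z$ be their union. By Lemma 2.2, the sets $C$, $D$, and $Z$ are feasible. We build the path in three steps.

**Building $D$.** Order $D$ by Lemma 3.6. For each prefix $S$, the set $P=S\cup Y$ is a compact subset of $D$, and $|Y|\le\ell$. Since $N[P]\subseteq D\cup K$ avoids $C$, we have $|N[P]|\le(1-\gamma)n$. So $S\in\mathcal F$, and we get a path from $\langle\emptyset\rangle^+$ to $\langle D\rangle^+$.

**Switching sides.** Move to $\langle C,D,\emptyset\rangle$. Follow a valid ordering of $Z$ whose prefixes are stages to reach $\langle C,D,Z\rangle$.

**Removing $C$.** Order $C$ by Lemma 3.6. For each prefix $S$, the set $P=S\cup Y$ is compact and satisfies $\|P\|\le\|C\|\le n$. So all prefixes belong to $\mathcal F$. Move to $\langle C\rangle^-$ and traverse the ordering in reverse to reach $\langle\emptyset\rangle^-$.

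Including the edge from the start node, the path has $|D|+|Z|+|C|+3\le n+3$ edges. ∎

**Lemma 3.8 (Size).** *The second part has at most $\bigl(2^{(1-\gamma)n}+(2\varphi)^{n/2}\bigr)n^{O(\log n)}$ nodes.*

*Proof.* Lemma 2.1 gives $|\mathcal F|\le(n+1)^{2\ell}\bigl(2^{(1-\gamma)n}+\varphi^n\bigr)$, and $\varphi\le\sqrt{2\varphi}$.

Now consider a switch node. If $Z\neq\emptyset$, then $U$ is determined by a component $F$ of $Z$ and a subset of $F$. Let $f=|F|$ in this case, and let $f=0$ if $Z=\emptyset$. Let $P$ be the smaller of $C$ and $D$. It is connected and satisfies
$$\|P\|=2|P|+|K|\le|C|+|D|+|K|\le n-f.$$
The set $P$ determines $K$. After that there are $O(n^2)$ choices for the triple $(C,D,F)$, and $2^f$ choices for the subset of $F$. By Lemma 2.1, there are at most $\varphi^{n-f}2^fn^{O(\log n)}$ switch nodes with this value of $f$. This bound increases with $f$, and $f\le n/2$. ∎

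### 3.4 Proof of Theorem 3.1

**Correctness.** Suppose that $\operatorname{tw}(G)\le k$. Take the decomposition from Theorem 2.5 and its central bag from Lemma 2.6. Either Lemma 3.4 or Lemma 3.7 applies, so the search graph is positive.

Now suppose that $\operatorname{tw}(G)>k$. We check that adjacent nodes have equivalent assertions.

- Edges of types 1, 2, 4, and 6 do not change the assertion.
- Edges of types 3 and 5 are covered by Lemma 3.2(1).
- For type 7, there is no edge between $D$ and $Z$. Thus $v$ is also eliminable after $D\cup U$, and Lemma 3.2(1) applies.
- For type 8, we have $D\cup Z=V\setminus(K\cup C)$. By Lemma 3.2(2), this set is clean if and only if $C$ is dirty.

The assertion at the start is true, since $\emptyset$ is clean. The assertion at $\langle\emptyset\rangle^-$ is false for the same reason. The assertion at a marked check node is false by Lemma 3.2(2). Hence the search graph is negative.

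**Local Computation.** Membership in $\mathcal F$ can be tested by trying all sets of at most $\ell$ deleted vertices. This takes time $n^{O(\log n)}$ and polynomial space. All other conditions on nodes and edges can be tested in polynomial time.

Every node has $O(n)$ candidate neighbours, and we can list them. For the edges of types 6 and 8, note that either of $C$ and $D$ determines $K$. The other one is then among the at most $n$ components of $V\setminus K$.

**Number of Nodes.** Since $\log\varphi<0.69425$, the exponents in Lemmas 3.5 and 3.8 satisfy
$$(1+\gamma)\log\varphi+\gamma<0.8866,\qquad 1-\gamma=0.8865,\qquad \tfrac12(1+\log\varphi)<0.8472.$$
This finishes the proof of Theorem 3.1. ∎

## 4 Searching the Graph

It remains to prove Lemma 2.7. Both methods are known [1, 3, 4], and we include short proofs for our implicit setting. Let $s$ be the start node, which we may assume to be unmarked. Put $L=4n$. Let $\Delta=O(n)$ be a power of two that bounds the degrees.

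### 4.1 The Randomised Algorithm

We use the random walk of Aleliunas, Karp, Lipton, Lovász, and Rackoff [1]. At a node $x$, draw $i\in\{1,\dots,\Delta\}$ uniformly. Move to the $i$th neighbour of $x$ if it exists, and stay at $x$ otherwise. Accept on reaching a marked node, and reject after $3LM\Delta$ steps.

*Proof of Lemma 2.7(1).* We store only the current node and a counter. A negative graph is never accepted.

The transition matrix is symmetric, so the stationary distribution on the component of $s$ is uniform. The expected return time to any node $x$ of this component is therefore at most $M$. From $x$, the walk moves to a given neighbour $y$ with probability $1/\Delta$. Hence the expected time to reach $x$ from $y$ is at most $M\Delta$.

In a positive graph, we sum this bound along a path of length at most $L$. The expected time to reach a marked node is at most $LM\Delta$. By Markov's inequality, we accept with probability at least $2/3$. ∎

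### 4.2 The Quantum Algorithm

We use the electric-network walk of Belovs [3]; see also Belovs and Reichardt [4]. There are two registers, each holding a string. Let $\bot$ be a string that is not a node, and put $|e_0\rangle=|s,\bot\rangle$. For every *unmarked* node $x$, define
$$|\alpha_x\rangle=\sum_{y\sim x}|x,y\rangle,\qquad|\beta_x\rangle=\sum_{y\sim x}|y,x\rangle,$$
where the sums range over all neighbours of $x$. For $x=s$, we add $|e_0\rangle$ to $|\alpha_s\rangle$.

Let $\Pi_A$ and $\Pi_B$ be the projections onto the span of the $|\alpha_x\rangle$ and the span of the $|\beta_x\rangle$. For a power of two $T$, put
$$W=(2\Pi_B-I)(2\Pi_A-I),\qquad p=\Bigl\|\frac1T\sum_{j=0}^{T-1}W^j|e_0\rangle\Bigr\|^2.$$

**Lemma 4.1.** *In a positive graph, $p\ge1/(L+1)$. In a negative graph, $p\le(M\Delta+1)/T^2$.*

*Proof.* **Positive graphs.** Let $s=x_0,\dots,x_r$ be a shortest path to a marked node, so $r\le L$. For $1\le i\le r$, put $|e_i\rangle=|x_{i-1},x_i\rangle$ if $i$ is odd, and $|e_i\rangle=|x_i,x_{i-1}\rangle$ if $i$ is even. Let
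$$|\chi\rangle=\sum_{i=0}^r(-1)^i|e_i\rangle.$$
Each vector $|\alpha_x\rangle$ or $|\beta_x\rangle$ contains either none of the $|e_i\rangle$ or exactly two consecutive ones. Here we use that $x_r$ is marked and so contributes no vector. Thus $\Pi_A|\chi\rangle=\Pi_B|\chi\rangle=0$, which gives $W|\chi\rangle=|\chi\rangle$.

It follows that $\langle\chi|W^j|e_0\rangle=1$ for all $j$. By Cauchy–Schwarz, $p\ge1/\|\chi\|^2\ge1/(L+1)$.

**Negative graphs.** All nodes in the component of $s$ are unmarked. Let $|a\rangle=\sum_x|\alpha_x\rangle$ and $|b\rangle=\sum_x|\beta_x\rangle$, where both sums range over this component. Then $|a\rangle=|e_0\rangle+|b\rangle$ and $\|a\|^2\le M\Delta+1$.

We have $\Pi_A|a\rangle=|a\rangle$. Since $|e_0\rangle$ is orthogonal to every $|\beta_x\rangle$, we also have $\Pi_B|a\rangle=|b\rangle$. Hence
$$W|a\rangle=2|b\rangle-|a\rangle=|a\rangle-2|e_0\rangle.$$
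The sum in the definition of $p$ therefore telescopes:
$$\sum_{j=0}^{T-1}W^j|e_0\rangle=\tfrac12(I-W^T)|a\rangle.$$
This vector has norm at most $\|a\|$. ∎

*Proof of Lemma 2.7(2).* Let $T$ be the least power of two with $T^2\ge10(L+1)(M\Delta+1)$. Use Hadamard gates to prepare a uniform superposition over $j\in\{0,\dots,T-1\}$ in a control register. Apply $W^j$ to $|e_0\rangle$, apply the Hadamard gates again, and measure the control register. The outcome is zero with probability exactly $p$.

By Lemma 4.1, this probability is at least $1/(L+1)$ for positive graphs and at most $1/(10(L+1))$ for negative graphs. So $O(L)$ repetitions distinguish the two cases. In total we use $\sqrt M\cdot n^{O(1)}$ controlled applications of $W$.

To implement $2\Pi_A-I$, we reversibly compute whether the first register holds an unmarked node $x$, together with its list of neighbours. If it does and $|\alpha_x\rangle\ne0$, we reflect the second register about the uniform superposition over this list, including $\bot$ when $x=s$. Otherwise we apply a phase of $-1$. Then we uncompute. The other reflection is symmetric.

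By Bennett's simulation [5], a computation with time $\tau$ and space $\sigma$ can be made reversible with time $\tau^{O(1)}$ and space $O(\sigma\log\tau)$. So one application of $W$ takes $n^{O(\log n)}$ gates and polynomially many qubits. Over a fixed universal gate set, the Solovay–Kitaev theorem [13] gives precision $2^{-Cn}$, for any constant $C$, at a further polynomial cost. This makes the accumulated error negligible. ∎

## A Standard Facts about Elimination

*Proof of Lemma 2.2.* Root the decomposition at a bag containing $K$. For each vertex $v$, let $t(v)$ be the highest node whose bag contains $v$. Order $V$ by non-increasing depth of $t(v)$, with the vertices of $K$ last. If $u$ and $u'$ are adjacent, then one of $t(u)$ and $t(u')$ is an ancestor of the other, where we count a node as its own ancestor.

Fix $v$, let $S$ be its set of predecessors, and let $C=C(S,v)$. For every $u\in C$, the node $t(u)$ is at least as deep as $t(v)$. Following paths from $v$ inside $C$, we see that all these nodes lie in the subtree of $t(v)$.

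Now let $u'\notin C$ be a neighbour of some $u\in C$. Then $u'$ comes after $v$, so $t(u')$ is an ancestor of $t(v)$. Also, $u'$ shares a bag with $u$, and this bag lies in the subtree of $t(v)$. Hence $u'\in X_{t(v)}$.

Thus $N(C)\subseteq X_{t(v)}\setminus\{v\}$, and the ordering is valid. The set $V\setminus K$ is one of its prefixes. ∎

*Proof of Lemma 2.3.* Find $k=\operatorname{tw}(G)$ with at most $n$ tests. If $n\le k+1$, output a single bag. Otherwise, let $G_v$ be the graph obtained by turning $N(v)$ into a clique and deleting $v$. This graph is connected.

There is a vertex $v$ of degree at most $k$ with $\operatorname{tw}(G_v)\le k$. Indeed, take a decomposition of width at most $k$ in which no bag is contained in an adjacent bag, and choose a vertex that occurs only in a leaf bag.

We find such a vertex with at most $n$ tests and recurse on $G_v$ with the same $k$. In the resulting decomposition, the clique $N(v)$ lies in some bag. Attaching a new bag $N[v]$ to it gives a decomposition of $G$ of width at most $k$. ∎
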